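\documentclass{article}
\usepackage{amsmath,amsfonts}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{corollary}{Corollary}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\Sym}{\operatorname{Sym}}
\begin{document}
\title{The decomposition of global conformal invariants at corners and in all degrees.}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Alexakis proved the conjecture of Deser and Schwimmer: on closed manifolds, a conformally invariant curvature integral is a multiple of the Euler characteristic plus the integral of a local conformal invariant. We solve the corresponding problem on manifolds with corners of any codimension, and for integrands that are forms of any degree. In both settings new invariants appear, and we find all of them. Each face of positive even dimension carries one for every smooth symmetric function of its dihedral angles. In even dimension $n$ and degree $r<n/2$ there is one for every Pontryagin form of degree $r$. As a consequence we classify the Weyl anomalies of manifolds with corners.

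These results follow from one vanishing theorem. Its proof does not use the theorem of Alexakis, and contains a short proof of it.
\end{abstract}

\tableofcontents

\section{Introduction.}

Our starting point is the conjecture of Deser and Schwimmer \cite{DS}, which Alexakis proved in a series of papers beginning with \cite{A1}; see also \cite{A2}. The conjecture concerns scalar integrands on closed manifolds. We remove both restrictions. In this introduction we state the results, compare them with earlier work, and describe the proof.

\subsection{Formulation of the problem.}

Throughout, $n\ge3$. A {\it corner of codimension $k$} is a Riemannian manifold $(X^n,g)$ with cooriented hypersurfaces $Y_1,\dots,Y_k$ whose unit normals $\nu_i$ are linearly independent along $\Sigma=\bigcap Y_i$. We put $m=n-k=\dim\Sigma$. If $k=0$ then $\Sigma=X$. The angles are recorded by the matrix $\gamma=(g(\nu_i,\nu_j))$. This is a map, in general not constant, from $\Sigma$ to the manifold $\Gamma_k$ of positive definite matrices with unit diagonal.

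Let $R$ be the curvature tensor of $g$ and $L_i$ the second fundamental form of $Y_i$. Applying the Gram--Schmidt process to the normals, we extend each orthonormal frame of $\Sigma$ to frames of $X$ and of each $Y_i$.

\begin{definition}
A tensor on $\Sigma$ is natural if its components in any orthonormal frame are universal polynomials in the components of the tensors $\nabla^jR$ and $\nabla^jL_i$, with coefficients that are smooth functions of $\gamma$. It has order $w$ if these components are multiplied by $c^{-w}$ when $g$ is replaced by $c^2g$, for constant $c$. It is a local conformal invariant if the same holds for every positive function $c$.
\end{definition}

Fix $0\le\kappa\le n$, and consider compact $n$-manifolds $X$ with corners of codimension at most $\kappa$. A point of $\partial^kX$ is a point of $X$ together with an ordered list of $k$ distinct local boundary hypersurfaces through it. Normals point inward.

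\begin{definition}
A global conformal invariant is a functional
\begin{equation}\label{I}
I(X,g)=\sum_{k=0}^{\kappa}\frac1{k!}\int_{\partial^kX}P_k\,dV
\end{equation}
which, for every such $X$, depends only on the conformal class of $g$. Here $P_k$ is a natural scalar of order $n-k$ on corners of codimension $k$, symmetric under relabelling of the $Y_i$.
\end{definition}

For $\kappa=0$ the theorem of Alexakis states that
\begin{equation}\label{alex}
P_0=W+\dv S+c\cdot\operatorname{Pfaff}(R),
\end{equation}
with $W$ a local conformal invariant and $S$ a natural vector field. One might expect, in general, to need only local conformal invariants and the Euler characteristics of the faces. This is false.

\medskip
{\it An example:} Let $n=4$ and $\kappa=2$. Let $\theta$ be the interior angle along $\Sigma$, $K$ the Gauss curvature of $\Sigma$, and $\vec H$ the trace of its vector-valued second fundamental form. Let $\mu_i$ be the inward unit normal of $\Sigma$ in $Y_i$, and $L_i^\circ$ the trace-free part of $L_i=g(\nabla_\cdot\,\cdot,\nu_i)$. Put
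$$B_i=(\dv_{Y_i}L_i^\circ)(\mu_i)+g(\vec H,\mu_i)L^\circ_i(\mu_i,\mu_i).$$
Along $e^{2t\sigma}g$, the first variations of $K\,dV$ and $B_i\,dV$ are $-\Delta_\Sigma\sigma\,dV$ and $2L_i(\mu_i,\nabla^\Sigma\sigma)\,dV$. Also $d\theta=-L_1(\mu_1,\cdot)-L_2(\mu_2,\cdot)$. So for {\it any} smooth $f$, the integrand of
\begin{equation}\label{example}
\int_\Sigma\Big(f(\theta)K+\tfrac12f'(\theta)(B_1+B_2)\Big)dV
\end{equation}
varies by $-\dv(f(\theta)\nabla^\Sigma\sigma)$, and (\ref{example}) is a global conformal invariant. On an intersection of two hemispheres of $S^4$ it equals $4\pi f(\theta)$. Every local conformal invariant of positive order vanishes there.

\medskip
Our first theorem shows that such invariants exist in all dimensions, and that there are no others. For $\gamma\in\Gamma_k$, let $S_\gamma\subset S^n$ be the intersection of $k$ round hemispheres with angle matrix $\gamma$. Call $k\le\kappa$ {\it critical} if $n-k$ is even and positive.

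\begin{theorem}\label{corners}
\begin{enumerate}
\item For each critical $k$, let $f_k$ be a smooth function on $\Gamma_k$ that is symmetric under relabelling. There is a global conformal invariant $I$ with $I(S_\gamma)=f_k(\gamma)$ for all critical $k$ and all $\gamma\in\Gamma_k$.
\item If a global conformal invariant vanishes on all these $S_\gamma$, then integration by parts brings it to the form (\ref{I}) with every $P_k$ a local conformal invariant.
\end{enumerate}
\end{theorem}

Conversely, integrals of local conformal invariants vanish on these $S_\gamma$, which are locally conformal to flat corners. If $\kappa=1$ there is exactly one critical $k$, and $\Gamma_k$ is a point. By Chern's formula for $\chi(X)$, every global conformal invariant of manifolds with boundary is therefore
$$c\,\chi(X)+\int_XW_0\,dV+\int_{\partial X}W_1\,dV,$$
with $W_0,W_1$ local conformal invariants.

Deser and Schwimmer were led to their conjecture by the Weyl anomaly. An anomaly is a functional like (\ref{I}) that depends linearly on a function $\sigma$ and satisfies the Wess--Zumino consistency condition. It is trivial if it is the conformal variation of a functional (\ref{I}). Precise definitions are in Section \ref{global}.

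\begin{corollary}\label{anomaly}
Setting $\sigma=1$ gives an isomorphism from Weyl anomalies modulo trivial ones onto global conformal invariants, integrands being taken modulo integration by parts on both sides.
\end{corollary}

Thus the Wess--Zumino condition places no restriction on how the Euler coefficient of a corner depends on its angles.

\medskip
{\it Forms of higher degree:} Now let $k=0$. A {\it Pontryagin form} is a polynomial in the forms $\operatorname{tr}R^{2j}$. Those of degree $0$ are the constants.

\begin{theorem}\label{degrees}
For $n$ even and $r<n/2$ there is a linear map $Q_r$ from Pontryagin $r$-forms to natural $r$-forms of order $n-r$ such that the following holds. Let $n\ge3$ and $r\ge0$ be arbitrary, and let $T$ be a natural $r$-form of order $n-r$. Then $\int_X\langle T,\varphi\rangle\,dV$ is conformally invariant, for every closed $r$-form $\varphi$ on every closed manifold, if and only if
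\begin{equation}\label{decomp}
T=W+\dv S+Q_r(\omega).
\end{equation}
Here $W$ is a local conformal invariant, $S$ is a natural $(r+1)$-form, and $\omega$ is a Pontryagin form uniquely determined by $T$. The last term is absent if $n$ is odd or $r\ge n/2$.
\end{theorem}

For $r=0$ this is (\ref{alex}). The Pfaffian is thus the first member of a series, the one that belongs to the Pontryagin form $1$. The case $r=1$ determines how far (\ref{alex}) is from being unique.

\begin{corollary}\label{unique}
If a scalar local conformal invariant of order $n$ is the divergence of a natural vector field, then it is the divergence of a conformally invariant natural vector field.
\end{corollary}

{\bf Related work:} Case, Graham, Kuo, Tyrrell and Waldron \cite{CGKTW} conjectured an analogue of (\ref{alex}) for even-dimensional submanifolds, and proved it for submanifolds of dimension two and four. For hypersurfaces it is the case $k=1$, $r=0$ of Theorem \ref{local} below. Other results on submanifolds are in \cite{MN,CKLTY2}. Boundary terms for four-manifolds were studied by Chang and Qing \cite{CQ}, and anomalies of four-dimensional boundaries were classified in \cite{CHORS}.

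Particular functions of the angles multiply the Pfaffian of a face in the Gauss--Bonnet formula of Allendoerfer and Weil \cite{AW}, and in McKeown's conformal version of it for four-manifolds \cite{McK}. Herzog and Shamir \cite{HS} found a related effect: the Euler anomaly of a boundary can depend on couplings defined in the interior.

Branson and Gover \cite{BG1} extended $Q$-curvature to operators on closed forms, and applied these to Pontryagin forms in \cite{BG2}. Their operators can serve as our $Q_r$; see the remark in Section \ref{reduce}. Theorem \ref{degrees} then says that their construction is complete. Examples of conformally invariant divergences, to which Corollary \ref{unique} applies, are given in \cite{CKLTY1}.

We are not aware of an earlier classification at corners, or in degree $r\ge1$.

\subsection{Outline of the argument.}

We arrange natural forms in a double complex, whose differentials are the divergence and the conformal variation $s$. Everything follows from two claims. The divergence is exact except on scalars. The variation $s$ is exact in positive degree except on forms of the middle degree $m/2$. The new invariants all come from this exception.

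After linearization, the divergence is the Koszul differential built from the translations of $\R^m$, and its homology is easy to find. The differential $s$ is built in the same way from the special conformal transformations. The main point is that the relevant representations of the conformal algebra are irreducible in orders below $n$. They therefore carry a nondegenerate form for which these two kinds of transformation are adjoint. This turns the second claim into another computation of Koszul homology. Alexakis asked in \cite{A1} for a deeper understanding of the algebra behind (\ref{alex}), and this adjointness offers one.

Several ingredients are borrowed. Descent through the double complex comes from the BRST treatment of anomalies, in particular \cite{Bo,BFL}. The first claim extends results of Gilkey \cite{G2} and of Brandt, Dragon and Kreuzer \cite{BDK}. The reduction to representations of the conformal algebra follows \cite{BEG}. Adjointness of translations and special conformal transformations is used to count operators modulo divergences in \cite{HLMM}.

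\section{Conventions and background.}

\subsection{Conventions.}

Latin indices $a,b$ run from $1$ to $m$ and are tangent to $\Sigma$. We write $\Lambda^r=\Lambda^r\R^m$. For $0\le r\le m$ these are pairwise non-isomorphic irreducible $O(m)$-modules. The part of order $w$ of a graded space $V$ is $V[w]$.

Let $\mathcal H$, $\mathcal X$, $\mathcal S$ be the spaces of formal symmetric $2$-tensors $h$, vector fields $\xi$ and functions $\sigma$ at $0\in\R^n$. Let $\mathcal U_i$ be the space of formal functions $u_i$ on the tangent hyperplane of $Y_i$, which the frame identifies with $\R^m\oplus\R^{k-1}$. A star denotes the linear functionals that involve finitely many Taylor coefficients. The coefficients $\partial^jh$ and $\partial^j\sigma$ have order $j$, while $\partial^j\xi$ and $\partial^ju_i$ have order $j-1$. For a functional $\phi$ put $D_\mu\phi=\phi\circ\partial_\mu$. Each starred space is a free module over $\R[D_1,\dots,D_m]$.

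\subsection{Normal coordinates.}

Fix a point of $\Sigma$ and a frame there, and take the associated normal coordinates. Then $g=\delta+h$ with $h_{\mu\nu}x^\nu=0$, and $Y_i$ is the graph of a function $u_i=O(|x|^2)$. The matrix $\gamma$ and the Taylor coefficients of $h$ and $u_i$ are subject to no other constraints. The {\it flat corner} is given by $h=0$, $u_i=0$.

Polynomials in these coefficients are the same as polynomials in the $\nabla^jR$ and $\nabla^jL_i$. For $h$ this is classical \cite{ABP}. For $u_i$ it follows by induction, because $\nabla^jL_i-\partial^{j+2}u_i$ is a polynomial in the coefficients of $h$ and the lower coefficients of $u_i$.

Every element of $\mathcal H$ is uniquely the sum of a Lie derivative $\mathcal L_\xi\delta$ and a tensor in normal form. So the linear functions of the normalized data form the spaces
\begin{align*}
N_0&=\{\phi\in\mathcal H^*:\ \phi(\mathcal L_\xi\delta)=0\text{ for all }\xi\},\\
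N_i&=\{\phi\in\mathcal U_i^*:\ \phi\text{ vanishes on affine functions}\},\quad 1\le i\le k.
\end{align*}
We will use the following observation. For data $(h,u)$ close to the flat corner, but not normalized, the value of $\phi\in N_0$ is $\phi(h)$ to first order. If $h=0$, the value of $\phi\in N_i$ is $\phi(u_i)$ to first order. Indeed, to first order, normalizing changes $h$ by a Lie derivative, and when $h=0$ it changes $u_i$ by an affine function.

Put $N=N_0\oplus\dots\oplus N_k$ and $N_\sigma=\{\phi\in\mathcal S^*:\phi(1)=0\}$. Define
$$\mathcal A^q=C^\infty(\Gamma_k)\otimes\Sym N\otimes\Lambda^qN_\sigma.$$
Its elements are natural expressions that depend, multilinearly and skew-symmetrically, on the differentials of $q$ functions $\sigma_1,\dots,\sigma_q$ on $X$.

\subsection{The double complex.}

For $T\in\mathcal A^q$ define
$$(sT)(\sigma_0,\dots,\sigma_q)=\sum_j(-1)^j\frac{d}{dt}\Big|_{t=0}T_{e^{2t\sigma_j}g}(\sigma_0,\dots,\widehat{\sigma_j},\dots,\sigma_q),$$
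where the $\sigma_j$ are normalized to vanish at the point considered. Then $s$ is an order-preserving derivation, $s^2=0$, and $s\gamma=0$. Put
$$\B^q_r=\big(\Lambda^r\otimes\mathcal A^q[m-r]\big)^{O(m)}.$$
We regard $T\in\B^q_r$ as an $r$-vector field with values in densities on $\Sigma$. As such it is unchanged by constant rescalings of $g$. The divergence $\dv:\B^q_r\to\B^q_{r-1}$ is then independent of the metric, so it commutes with $s$. Also $\dv^2=0$. An element of $\B_r^0$ is a local conformal invariant exactly when $s$ annihilates it.

Let $\C^j$ be the space of natural $j$-forms on $\Sigma$ of order $j$. Thus $\C^0=C^\infty(\Gamma_k)$. For $k=0$, a theorem of Gilkey \cite{G1,ABP} states that $\C^j$ is the space of Pontryagin $j$-forms. The next lemma uses his index count.

\begin{lemma}\label{count}
Let $T\in(\Lambda^r\otimes\mathcal A^q[w])^{O(m)}$, where $r\le m$. If $w<r$ then $T=0$. If $w=r$ then $sT=0$, and $T=\omega\wedge d\sigma_1\wedge\dots\wedge d\sigma_q$ for a unique $\omega\in\C^{r-q}$. In particular $\B^q_r=0$ for $r>m/2$.
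\end{lemma}

{\it Proof:} By Weyl's theorem on orthogonal invariants, $T$ is a sum of contractions of Taylor coefficients, skew-symmetrized in $r$ free indices. A factor $\partial^jh$ has order at least $2$ and can carry at most two free indices. A factor $\partial^ju_i$ or $\partial^j\sigma$ has order at least $1$ and can carry at most one. Hence $r\le w$.

If $r=w$, every factor has the least possible order and the greatest possible number of free indices. So $T$ has the stated form, and $\omega$ is a polynomial in the undifferentiated tensors $R$ and $L_i$. The variations of $R$ and $L_i$ involve only the Hessian and the normal derivatives of $\sigma$. But the first part of the argument, applied to $s\omega$, shows that $s\omega$ involves only the tangential gradient of $\sigma$. So $s\omega=0$, and hence $sT=0$. $\Box$

\medskip
A scalar of order $m$ that changes sign with the orientation of $\Sigma$ is an element of $\C^m$. By the lemma it is a local conformal invariant. So nothing is lost by considering only $O(m)$-invariants.

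\section{The two main claims, and the derivation of the theorems.}

\begin{proposition}\label{rows}
Let $r\ge1$ and $q\ge0$. If $T\in\B^q_r$ and $\dv T=0$, then $T\in\dv\B^q_{r+1}$.
\end{proposition}

\begin{proposition}\label{columns}
Let $r<m/2$ and $q\ge1$. If $T\in\B^q_r$ and $sT=0$, then $T\in s\B^{q-1}_r$.
\end{proposition}

These are proved in Sections \ref{easy} and \ref{hard}. In this section we assume them.

\subsection{The local decomposition.}\label{reduce}

For $r<m/2$ put
$$\mathcal G_r=\{T\in\B^0_r:\ sT\in\dv\B^1_{r+1}\}.$$
Let $\mathcal G_r'\subset\mathcal G_r$ consist of the sums $W+\dv S$, with $sW=0$ and $S\in\B^0_{r+1}$.

\begin{theorem}\label{local}
If $m$ is odd then $\mathcal G_r=\mathcal G_r'$. If $m$ is even there is a canonical isomorphism $\mathcal G_r/\mathcal G_r'\cong\C^r$.
\end{theorem}

{\it Proof:} A {\it chain} is a sequence $T_q\in\B^q_{r+q}$, $q\ge0$, with
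\begin{equation}\label{chain}
sT_q=\dv T_{q+1}.
\end{equation}
Every $T_0\in\mathcal G_r$ begins a chain. Indeed (\ref{chain}) implies $\dv sT_{q+1}=0$, so Proposition \ref{rows} provides $T_{q+2}$. By Lemma \ref{count}, $T_q=0$ for $r+q>m/2$. If $m$ is even and $e=m/2-r$, the same lemma gives
$$T_e=\omega\wedge d\sigma_1\wedge\dots\wedge d\sigma_e,\qquad\omega\in\C^r.$$
We show that $T_0\mapsto\omega$ is the required map.

Suppose first that $T_0=W+\dv S_0\in\mathcal G_r'$. By Proposition \ref{rows} and induction, $T_q=sS_{q-1}+\dv S_q$ for $q\ge1$, with $S_q\in\B^q_{r+q+1}$. Lemma \ref{count} gives $sS_{e-1}=0$ and $S_e=0$. So $\omega=0$. Taking $T_0=0$, we also see that $\omega$ does not depend on the choice of chain.

Suppose next that $m$ is odd or $\omega=0$. Let $T_q$ be the last nonzero term, and assume $q\ge1$. Then $sT_q=0$ and $r+q<m/2$, so $T_q=sS$ by Proposition \ref{columns}. Replacing $T_{q-1}$ by $T_{q-1}-\dv S$ and $T_q$ by $0$ gives a shorter chain. Repeating this, we find that $T_0\in\mathcal G'_r$.

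Finally, let $\omega\in\C^r$ be given, and define $T_e$ as above. Then $s\dv T_e=0$, so Proposition \ref{columns} gives $T_{e-1}$ with $sT_{e-1}=\dv T_e$. Again $s\dv T_{e-1}=\dv^2T_e=0$, and we continue until we reach $T_0$. $\Box$

\medskip
The next lemma passes from an integral identity to a local one.

\begin{lemma}\label{integral}
Let $T\in\B^1_0$. Suppose that $\int_\Sigma T(\sigma)\,dV=0$ for every corner and every $\sigma$ of small support. Then $T\in\dv\B^1_1$.
\end{lemma}

{\it Proof:} For a multi-index $J$ of normal directions, let $\sigma_J$ be the corresponding Taylor coefficient of $\sigma$, viewed as a function on $\Sigma$. Every Taylor coefficient of $\sigma$ is a tangential derivative of some $\sigma_J$, modulo terms with fewer derivatives of $\sigma$. Integration by parts therefore gives
$$T(\sigma)=\dv S(\sigma)+V^a\nabla_a\sigma+\sum_{J\ne\emptyset}U^J\sigma_J,$$
with $S\in\B^1_1$, $V\in\B^0_1$ and $U^J$ natural. The $\sigma_J$, including $\sigma|_\Sigma$, can be prescribed independently. Hence $U^J=0$ and $\dv V=0$. By Proposition \ref{rows}, $V^a=\nabla_bZ^{ba}$ with $Z\in\B^0_2$. Then $V^a\nabla_a\sigma=\nabla_b(Z^{ba}\nabla_a\sigma)$. $\Box$

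\medskip
{\it Proof of Theorem \ref{degrees}:} For $r\ge n/2$ use Lemma \ref{count}. Let $r<n/2$. If $T\in\mathcal G_r$, integration by parts shows that its pairing with closed forms is conformally invariant. Conversely, assume this invariance. For $r=0$, Lemma \ref{integral} gives $T\in\mathcal G_0$. For $r\ge1$, exact forms $\varphi$ give $\dv sT=0$, so $T\in\mathcal G_r$ by Proposition \ref{rows}. Now apply Theorem \ref{local}, taking for $Q_r$ any linear section of $\mathcal G_r\to\C^r$. $\Box$

\medskip
{\it Proof of Corollary \ref{unique}:} Suppose $T\in\B^0_1$ and $s\dv T=0$. Then $T\in\mathcal G_1$ by Proposition \ref{rows}. Since $\C^1=0$ when $k=0$, we have $T=W+\dv S$. So $\dv T=\dv W$. $\Box$

\medskip
{\it Remark:} Let $\tilde Q_j$, $0\le j\le n/2$, be the operators of \cite{BG1} on closed $j$-forms. The last is a nonzero constant. For $j<n/2$, the conformal variation of $\tilde Q_j\varphi$ is a nonzero multiple of $\dv\tilde Q_{j+1}(d\sigma\wedge\varphi)$. So suitable nonzero multiples of $\tilde Q_{r+q}(d\sigma_1\wedge\dots\wedge d\sigma_q\wedge\omega)$ form a chain, and one may take $Q_r=\tilde Q_r$. We do not use this.

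\subsection{Assembling the faces.}\label{global}

We write $\B^q_r(k)$ for the part of $\B^q_r$, in codimension $k$, that is symmetric under relabelling. By averaging, the preceding results hold for these subspaces. Put $\mathbf B^q_r=\bigoplus_{k\le\kappa}\B^q_r(k)$.

Define the flux $\beta:\B^q_r(k)\to\B^q_{r-1}(k+1)$ as follows. Given $k+1$ hypersurfaces, omit one, and evaluate $T$ on the intersection of the others. Contract it with the outward unit conormal to the omitted hypersurface within that intersection. Then sum over the $k+1$ choices. For $k=\kappa$ put $\beta=0$.

In coordinates where the hypersurfaces are $\{y^i=0\}$, the contraction takes the density $T^{\cdots}$ to $-T^{y^i\cdots}$. So $\beta$ commutes with $s$, anticommutes with $\dv$, and has square zero. Thus $\mathbf d=\dv-\beta$ satisfies $\mathbf d^2=0$. By the divergence theorem, the functional (\ref{I}) vanishes on $\mathbf d\mathbf B_1^q$. {\it Integration by parts} means addition of an element of this space.

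Form total complexes by placing $\B^q_r$ in degree $q-r$. Let $\mathbf B_{\ge k}\subset\mathbf B$ be the subcomplex of terms of codimension at least $k$.

\begin{lemma}\label{total}
The total complex of $\mathbf B_{\ge k}$ has no cohomology in positive degrees.
\end{lemma}

{\it Proof:} Filtering by codimension, it suffices to treat a single $\B(k)$. In positive total degree we have $q>r$. For such $q$, the differential $s$ is exact at $\B^q_r$ if $r<m/2$, by Proposition \ref{columns}. If $r\ge m/2$ then $\B^q_r=0$, since its elements would have order $m-r<q$. $\Box$

\medskip
{\it Proof of Theorem \ref{corners}:} Let $k$ be critical, and let $f\in C^\infty(\Gamma_k)$ be symmetric. Theorem \ref{local} gives a symmetric chain with $r=0$ and $\omega=f$. After inserting signs, this is a cocycle of degree $0$ in $\mathbf B_{\ge k}/\mathbf B_{\ge k+1}$. By Lemma \ref{total} it lifts to a cocycle in $\mathbf B_{\ge k}$. Let $E_{k,f}$ be the component of the lift in $\mathbf B^0_0$. Then $sE_{k,f}\in\mathbf d\mathbf B^1_1$, so $E_{k,f}$ defines a global conformal invariant.

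This invariant vanishes on $S_\gamma$ for $\gamma\in\Gamma_j$, $j<k$. By Lemma \ref{sphere} in the Appendix,
\begin{equation}\label{value}
E_{k,f}(S_\gamma)=c_mf(\gamma)\quad\text{for }\gamma\in\Gamma_k,\qquad c_m\ne0.
\end{equation}
The first statement of the theorem follows by induction on $k$.

Now let $I$ be any global conformal invariant, and let $P_k$ be its first nonzero integrand. If $k=n$, then $P_k$ is a function of the angles, hence a local conformal invariant. Let $k<n$. Every germ of a corner of codimension $k$ occurs on $S^m\times[0,1]^k$. Varying the metric by functions $\sigma$ of small support, we see that $sP_k$ satisfies the hypothesis of Lemma \ref{integral}. So $P_k\in\mathcal G_0$.

By Theorem \ref{local}, we can remove $P_k$ by subtracting a local conformal invariant, an element of $\mathbf d\B^0_1(k)$, and, if $k$ is critical, some $E_{k,f}$. This changes only the integrands of codimension at least $k$, and preserves conformal invariance. By induction,
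\begin{equation}\label{final}
(P_0,\dots,P_\kappa)=(W_0,\dots,W_\kappa)+\mathbf dS+\sum_{k\text{ critical}}E_{k,f_k},
\end{equation}
where the $W_k$ are local conformal invariants. If $I$ vanishes on $S_\gamma$ for all critical $k$, then (\ref{value}) shows successively that each $f_k$ is zero. Choosing $E_{k,0}=0$, we obtain the second statement. $\Box$

\medskip
To define anomalies, let $\hat{\mathbf B}$ be constructed like $\mathbf B$, but allowing the functions $\sigma_j$ to appear undifferentiated. Put $\mathbf F^q=\mathbf B^q_0/\mathbf d\mathbf B^q_1$, and define $\hat{\mathbf F}^q$ likewise. A {\it Weyl anomaly} is an element $A\in\hat{\mathbf F}^1$ with $sA=0$. It is {\it trivial} if $A\in s\mathbf F^0$.

\medskip
{\it Proof of Corollary \ref{anomaly}:} Inserting the constant function $1$ gives exact sequences
$$0\to\mathbf B^q\to\hat{\mathbf B}^q\to\mathbf B^{q-1}\to0.$$
They are compatible with $\mathbf d$, and with $s$ up to sign. By Proposition \ref{rows} and the filtration by codimension, $\mathbf d$ is exact on $\mathbf B_r^q$ for $r\ge1$. This has two consequences. The sequence $0\to\mathbf F^q\to\hat{\mathbf F}^q\to\mathbf F^{q-1}\to0$ is exact, and $\mathbf F$ has the cohomology of the total complex of $\mathbf B$.

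Lemma \ref{total} now gives $H^1(\mathbf F)=H^2(\mathbf F)=0$, and hence $H^1(\hat{\mathbf F})\cong H^0(\mathbf F)$. By (\ref{final}), $H^0(\mathbf F)$ is the space of integrands of global conformal invariants, modulo integration by parts. $\Box$

\section{Proof of Proposition \ref{rows}: the easy claim.}\label{easy}

\subsection{Koszul homology.}

Let $V$ be a graded $\R[D_1,\dots,D_m]$-module with a compatible action of $O(m)$. We write $H_j(V)$ for the homology of $\Lambda^j\otimes V$ under $\sum_a\iota_a\otimes D_a$, where $\iota_a$ is contraction with $e_a$. We give $\Lambda^j$ order $j$, so that the differential preserves order. If $V$ is free then $H_j(V)=0$ for $j\ge1$. On tensor products the $D_a$ act by the Leibniz rule.

We say that $V$ has {\it type} $(\ell,F)$ if there is an exact sequence of such modules
$$0\to V\to E^1\to\dots\to E^\ell\to F\to0$$
with the $E^i$ free.

\begin{lemma}\label{shift}
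Suppose that $V_i$ has type $(\ell_i,F_i)$. Then $V=\bigotimes V_i$ has type $(\ell,F)$, where $\ell=\sum\ell_i$ and $F=\bigotimes F_i$. Moreover $H_j(V)\cong H_{j+\ell}(F)$ for $j\ge1$, compatibly with the order and with $O(m)$.
\end{lemma}

{\it Proof:} The tensor product of a free module with any module is free. So we may tensor the sequence for $V_1$ with $V_2$, tensor the sequence for $V_2$ with $F_1$, and splice the two. The first statement follows by induction. The second follows from the long exact homology sequences. $\Box$

\medskip
We say that an $O(m)$-module has {\it at most $\ell$ indices} if it embeds in the $\ell$-th tensor power of the sum of $\R^m$ and a trivial module.

\begin{lemma}\label{det}
A module with at most $\ell<m$ indices does not contain the determinant representation.
\end{lemma}

{\it Proof:} Each basis tensor omits some $e_a$, so it is fixed by the reflection in $e_a$. Its coefficient in a tensor that transforms by the determinant is therefore zero. $\Box$

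\subsection{The divergence.}

Filter $\mathcal A$ by {\it length}, counting a factor from $N_0$ twice and a factor from $N_1,\dots,N_k$ or $N_\sigma$ once. The covariant derivative $\nabla_a$ along $\Sigma$ is a derivation. We claim that it equals $D_a$ modulo terms of greater length.

For a function of $\gamma$, the derivative vanishes at the flat corner, so it has positive length. For $\phi\in N_\sigma$, it equals $D_a\phi$ at the flat corner. For $\phi\in N_i$ with $i\ge1$, the terms of length one are found by linearizing in $u$ with $h=0$, and they give $D_a\phi$. For $\phi\in N_0$, the derivative vanishes whenever $g$ is flat. So each of its terms has a factor from $N_0$, and the terms of length two form its linearization $D_a\phi$. This proves the claim.

The filtration of $\B^q_r$ is finite. It therefore suffices to show that
\begin{equation}\label{goalrows}
H_r(V)[m]^{O(m)}=0\qquad\text{for }r\ge1,
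\end{equation}
where $V$ is a tensor product of symmetric powers of $N_0,\dots,N_k$ and an exterior power of $N_\sigma$. Since these powers are direct summands of tensor powers, we may take $V$ to be a tensor product of copies of the modules themselves.

By definition there are exact sequences
\begin{gather*}
0\to N_0\to\mathcal H^*\to\mathcal X^*\to\{\text{Killing fields of }\R^n\}^*\to0,\\
0\to N_i\to\mathcal U_i^*\to\{\text{affine functions}\}^*\to0,\qquad
0\to N_\sigma\to\mathcal S^*\to\R\to0.
\end{gather*}
The last terms have at most $2$, $1$ and $0$ indices, and have no part of positive order. By Lemma \ref{shift}, $H_r(V)\cong H_{r+\ell}(F)$, where $F$ has at most $\ell$ indices and no part of positive order.

A nonzero element of order $m$ in $\Lambda^{r+\ell}\otimes F$ can exist only if $r+\ell=m$. Then $\ell<m$, and $\Lambda^m\otimes F$ has no $O(m)$-invariants by Lemma \ref{det}. This proves (\ref{goalrows}). $\Box$

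\section{Proof of Proposition \ref{columns}: the hard claim.}\label{hard}

The differential $s$ is linear over $C^\infty(\Gamma_k)$. So $\B_r^\bullet$ consists of the sections of a complex of vector bundles of finite rank over $\Gamma_k$. If this complex is exact in degree $q$ on each fibre, then $ss^*+s^*s$ is invertible in degree $q$, and the complex of sections is exact there too. We therefore fix $\gamma$.

\subsection{Reduction to representations of the conformal algebra.}

For $b\in\R^n$ put
$$\xi_b=(b\cdot x)x-\tfrac12|x|^2b,\qquad\text{so that}\quad\mathcal L_{\xi_b}\delta=2(b\cdot x)\delta.$$
The conformal algebra $\mathfrak{so}(n+1,1)$ of $\R^n$ acts on $\mathcal H$ by $\xi\cdot h=\mathcal L_\xi h-\frac2n(\dv\xi)h$. Its subalgebra $\mathfrak{so}(n,1)$ tangent to the $i$-th hyperplane acts on $\mathcal U_i$ by $\xi\cdot u=\xi(u)-\frac1n(\dv\xi)u$. We write $K_\mu$ for the transpose of the action of $\xi_{e_\mu}$. It lowers the order by one. The subspaces
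\begin{align*}
M_0&=\{\phi\in N_0:\ \phi(\sigma\delta)=0\text{ for all }\sigma\},\\
M_i&=\{\phi\in N_i:\ \phi(|x|^2)=0\},\quad 1\le i\le k,
\end{align*}
are submodules for the respective algebras. All of them are modules for the conformal algebra $\mathfrak g=\mathfrak{so}(m+1,1)$ of $\R^m$, which is generated by the $D_a$ and $K_a$. The dilation in $\mathfrak g$ measures the order.

Now filter $\mathcal A$ by the number of factors, counting each factor once. Write $s=s_0+s_1+\cdots$, where $s_j$ adds $j$ factors. We compute the first two pages of the resulting spectral sequence.

\medskip
{\it The first page.} The derivation $s_0$ vanishes on $N_\sigma$. On $N$ it is the linear map $N\to N_\sigma$ given by the conformal variation at the flat corner.

On $N_0$ this map has kernel $M_0$. By Liouville's theorem, $\sigma\delta$ is a Lie derivative of $\delta$ exactly when $\sigma$ is affine. So $N_\sigma/s_0N_0$ is the dual of the space of linear functions $b\cdot x$.

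For $\sigma=b\cdot x$, the flow of $\xi_b$ takes $e^{2t\sigma}\delta$ to $\delta$, to first order in $t$. It takes the $i$-th hyperplane to the graph of $-\frac t2(b\cdot\nu_i)|x|^2$. Thus the image of $\phi\in N_i$ in $N_\sigma/s_0N_0$ is $b\mapsto-\frac12(b\cdot\nu_i)\phi(|x|^2)$.

The $\nu_i$ form a basis of the normal space. So the cokernel of $s_0:N\to N_\sigma$ has as a basis the tangential derivatives $\partial_a\sigma$, and its kernel $M$ lies in an exact sequence
\begin{equation}\label{M}
0\to M_0\to M\to M_1\oplus\dots\oplus M_k\to0.
\end{equation}
By the exactness of the Koszul complex of an isomorphism, the cohomology of $s_0$ in degree $q$ is $\Lambda^q\otimes\Sym M$. The class of a cocycle is obtained by evaluating it on functions $b\cdot x$ with $b\in\R^m$.

\medskip
{\it The differential on the first page.} This is a derivation that annihilates the $\partial_a\sigma$. To find it on $\phi\in M$, we evaluate $\phi$ at the metric $e^{2tb\cdot x}(\delta+h)$, with $b\in\R^m$, and take the term that is linear in $t$ and linear in $(h,u)$.

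The field $\xi_b$ vanishes to second order at $0$ and is tangent to all the hyperplanes. Applying its flow leaves the frame unchanged. To the order considered, it replaces our data by
$$\delta+h-t\,\xi_b\cdot h,\qquad u_i-t\,\xi_b\cdot u_i.$$
So the differential preserves $M_0$, and on $M_0$ and on each quotient $M_i$ in (\ref{M}) it is $-\sum_a\partial_a\sigma\wedge K_a$.

Filter $\Sym M$ by the powers of the ideal generated by $M_0$. All our filtrations are finite in each order. Hence Proposition \ref{columns} follows from the next lemma.

\begin{lemma}\label{core}
Let $V=\Sym^{j_0}M_0\otimes\dots\otimes\Sym^{j_k}M_k$ and $r<m/2$. The complex
\begin{equation}\label{Cq}
C^q=\big(\Lambda^r\otimes\Lambda^q\otimes V[m-r-q]\big)^{O(m)},
\end{equation}
with differential $\sum_a(e_a\wedge)\otimes K_a$ acting on the last two factors, is exact for $q\ge1$.
\end{lemma}

\subsection{Proof of Lemma \ref{core}.}

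{\it Passing to the adjoint.} By Lemma \ref{form} in the Appendix, each $M_i$ has an $O(m)$-invariant symmetric bilinear form with the following properties. Different orders are orthogonal, $K_a$ is adjoint to $D_a$, and the form is nondegenerate in every order less than $n$. These forms induce a form on $V$.

Exactness at $C^q$ involves only the spaces $V[w]$ with $w\le m-r-q+1\le m$. If $k\ge1$, then $m<n$ and the form is nondegenerate on these spaces. If $k=0$ and $j_0\ne1$ the same is true, because each factor then has order at most $n-2$.

When $k=0$ and $j_0=1$, the only case that involves order $n$ is $r=0$, $q=1$. There $C^1=(\R^n\otimes M_0[n-1])^{O(n)}=0$. Indeed, every $O(n)$-natural vector that is linear in the Taylor coefficients of $h$ is a combination of $\Delta^j\dv h$, $\partial\Delta^j\dv\dv h$ and $\partial\Delta^j\operatorname{tr}h$. These vanish on transverse trace-free tensors, which at each nonzero frequency complement the tensors $\mathcal L_\xi\delta+\sigma\delta$.

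In all other cases we may take adjoints. The adjoint of the differential of (\ref{Cq}) is $\sum_a\iota_a\otimes D_a$. So, with $p=m-r$, it remains to show that
\begin{equation}\label{goalcols}
\Lambda^r\text{ does not occur in the $O(m)$-module }H_q(V)[p]\qquad\text{for }q\ge1.
\end{equation}
As before, we may replace $V$ by a tensor product of copies of the $M_i$.

\medskip
{\it Reduction to finite dimensions.} Let $\mathcal H_0$ be the quotient of $\mathcal H$ by the tensors $\sigma\delta$. There are exact sequences of $\mathfrak g$-modules
\begin{gather*}
0\to M_0\to\mathcal H_0^*\to\mathcal X^*\to\mathfrak{so}(n+1,1)^*\to0,\\
0\to M_i\to\mathcal U_i^*\to\operatorname{span}\{1,x^\mu,|x|^2\}^*\to0.
\end{gather*}
Their last terms have at most $2$ and $1$ indices. By Lemma \ref{shift}, $H_q(V)\cong H_{q+\ell}(F)$, where $F$ is a finite-dimensional $\mathfrak g$-module with at most $\ell$ indices.

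\medskip
{\it The homology of $F$.} The $D_a$ span the nilradical of a parabolic subalgebra of $\mathfrak g$, with Levi factor $\mathfrak g_0=\mathfrak{so}(m)\oplus\R$. Kostant's theorem \cite{Ko} describes the nilradical homology of an irreducible finite-dimensional module: the highest weights of its $\mathfrak g_0$-constituents lie in one orbit of the shifted action of the Weyl group, and this orbit determines the module. In particular, after complexification, the homologies of two non-isomorphic irreducible modules have no $\mathfrak g_0$-constituent in common.

As a $\mathfrak g_0$-module, $\Lambda^r$ placed in order $p$ is isomorphic to $\Lambda^p$, which is the $p$-th homology of the trivial module. So it can occur in $H_{q+\ell}(F)$ only through the invariant summand $F^{\mathfrak g}$ of $F$. This summand has order $0$, and
$$H_{q+\ell}(F^{\mathfrak g})=\Lambda^{q+\ell}\otimes F^{\mathfrak g}.$$
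For this to have order $p$ we need $q+\ell=p$. Then $\ell<m$, since $q\ge1$.

The group $SO(m)$ acts trivially on $F^{\mathfrak g}$. By Lemma \ref{det}, so does $O(m)$. Hence $\Lambda^p\otimes F^{\mathfrak g}$ is a sum of copies of $\Lambda^p$. Since $p\ne r$, it does not contain $\Lambda^r$. This proves (\ref{goalcols}), and with it Lemma \ref{core} and Proposition \ref{columns}. $\Box$

\section{Appendix: two technical tools.}

{\bf The bilinear form.} The calculation below amounts to the classification of low-order invariant operators on $\mathcal H_0$ and $\mathcal U_i$. For $\mathcal H_0$, compare \cite{GH}.

\begin{lemma}\label{form}
Each of $M_0,\dots,M_k$ has an $O(m)$-invariant symmetric bilinear form for which different orders are orthogonal, $K_a$ is adjoint to $D_a$, and each part of order less than $n$ is nondegenerate.
\end{lemma}

{\it Proof:} We work with the full conformal algebra of $\R^d$, where $d=n$ for $M_0$ and $d=n-1$ for the other $M_i$. If $n=3$, then $M_0$ vanishes in orders less than $3$ and we take the zero form.

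In every other case the module is generated under the $D_\mu$ by its lowest part $M^{low}$. For $M_0$ this part consists of the components of the linearized Weyl tensor, and the statement is the linearized Weyl--Schouten theorem. For $M_i$ it consists of the components of the trace-free Hessian, whose kernel is spanned by $1,x^\mu,|x|^2$.

The module is therefore a quotient of the induced module $\R[D_1,\dots,D_d]\otimes M^{low}$. The latter carries the Shapovalov form \cite{Sh}. This is the symmetric $O(d)$-invariant form that extends the Euclidean inner product on $M^{low}$, keeps different orders orthogonal, and makes $K_\mu$ adjoint to $D_\mu$. Any graded submodule that misses $M^{low}$ lies in its radical. So the form descends to our module.

The radical of the descended form misses $M^{low}$ and is stable under the $K_\mu$. Its elements of least order are thus annihilated by every $K_\mu$. It suffices to show that no nonzero element of order less than $n$, outside $M^{low}$, has this property. We represent functionals by polynomials $f(z)$, homogeneous of degree $j$. Under transposition $\partial/\partial x^\mu$ becomes $z_\mu$, and $x^\mu$ becomes $\partial_\mu=\partial/\partial z_\mu$.

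For $M_i$, the functional $f(\partial)u(0)$ has order $j-1$, and we may assume $j>2$. The equation $K_\mu f=0$ reads
$$(j-2)\,\partial_\mu f=\tfrac12z_\mu\Delta f.$$
So $f$ is constant on the unit sphere, and $f=c|z|^j$. If $c\ne0$, substitution gives $j-2=\frac12(j+n-3)$. Then the order $j-1$ equals $n$.

For $M_0$, the functional $f_{\alpha\beta}(\partial)h_{\alpha\beta}(0)$ has order $j$. Here $f$ is symmetric and trace-free, and $z_\alpha f_{\alpha\beta}=0$. Thus $f$ restricts to a trace-free tensor on the sphere $S^{n-1}$. With $v_\beta=\partial_\alpha f_{\alpha\beta}$, the equation $K_\mu f=0$ reads
$$(j-1)\partial_\mu f_{\alpha\beta}+\partial_\alpha f_{\mu\beta}+\partial_\beta f_{\mu\alpha}
=\delta_{\mu\alpha}v_\beta+\delta_{\mu\beta}v_\alpha+\tfrac12z_\mu\Delta f_{\alpha\beta}.$$
Take all indices tangent to the sphere. The last term drops out, $\partial$ becomes the covariant derivative $\nabla$, and $v$ becomes the divergence of $f$ on the sphere. Let $2<j<n$. The trace over $\mu,\alpha$ gives $jv=nv$, so $v=0$. The equation becomes
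$$(j-2)\nabla_\mu f_{\alpha\beta}=-(\nabla_\mu f_{\alpha\beta}+\nabla_\alpha f_{\mu\beta}+\nabla_\beta f_{\mu\alpha}).$$
Hence $\nabla f$ is totally symmetric, and then $(j+1)\nabla f=0$. A parallel trace-free symmetric $2$-tensor on $S^{n-1}$ is zero, so $f=0$. $\Box$

\medskip
{\bf The value on a spherical corner.}

\begin{lemma}\label{sphere}
Let $m$ be even and positive. Let $T_0,\dots,T_{m/2}$ be a chain with $r=0$ and $\omega=f\in C^\infty(\Gamma_k)$. On the deepest face $\Sigma=S^m$ of $S_\gamma$ we have $\int_\Sigma T_0\,dV=c_mf(\gamma)$, where $c_m\ne0$ depends only on $m$.
\end{lemma}

{\it Proof:} Orient $\Sigma$, and regard $T_q$ as an $(m-q)$-form on it. Let $\phi_y$ be a smooth family of functions on $S^n$, with $y$ in a manifold $B$. Evaluate $T_q$ at the metric $e^{2\phi_y}g$ and on the functions $\partial_{v_1}\phi_y,\dots,\partial_{v_q}\phi_y$, where $v_i\in T_yB$. This defines a form $\Omega_q$ of bidegree $(m-q,q)$ on $\Sigma\times B$. The exterior derivatives along $\Sigma$ and $B$ correspond to $\dv$ and $s$. By (\ref{chain}), the form $\Omega=\Omega_0\pm\Omega_1\pm\cdots$ is closed for suitable signs.

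For $y\in\Sigma$, choose $\psi_y$, smooth in $y$, with $\psi_y(x)=-\log\frac{1+x\cdot y}2$ for $x$ near $y$. Take $B=[0,1]\times\Sigma$ and the family $t\psi_y$. Pull $\Omega$ back by $(t,y)\mapsto(y,t,y)$. By Stokes' theorem, $\int_\Sigma T_0\,dV$ equals the integral of this pullback over $\{t=1\}$.

Near $y$, the metric $e^{2\psi_y}g$ and the bounding great spheres form the flat corner in the stereographic coordinate $z=2x^\perp/(1+x\cdot y)$. Here $x^\perp$ is the component of $x$ orthogonal to $y$. For $v\in T_y\Sigma$, the function $\partial_v\psi_y=-\frac12z\cdot v$ is linear.

At the flat corner and on linear functions, $T_q$ vanishes unless its order $m-q$ equals $q$. So only $T_{m/2}=f\,d\sigma_1\wedge\dots\wedge d\sigma_{m/2}$ contributes. Its pullback is $\pm2^{-m/2}\binom m{m/2}f(\gamma)$ times the volume form of $S^m$. $\Box$

\end{document}
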